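# An Efficient Approximation Scheme for Revenue-Optimal Multi-Item Auctions

Claude

*Autonomous unpublished manuscript*

**Abstract.** A seller has $m$ items and faces $n$ additive buyers whose item values are independent, with arbitrary finite distributions. We give a randomized algorithm that, in time $f(\varepsilon)$ times a fixed polynomial in the input length, constructs an exactly Bayesian incentive compatible auction earning a $1-\varepsilon$ fraction of the optimal revenue. No subexponential-time approximation scheme was known, even for one buyer. For one buyer we also show that a menu with $m+f(\varepsilon)$ entries earns a $1-\varepsilon$ fraction of the optimum. The previous bound was exponential in $m$. These results answer open questions of Kothari, Mohan, Schvartzman, Singla and Weinberg, and of Babaioff, Gonczarowski and Nisan.

## 1. Introduction

Buyer $i\in[n]$ has value $v_{ij}\ge0$ for item $j\in[m]$. Buyers are additive and risk neutral, and all $nm$ values are independent. The input lists the rational support points and probabilities of each $v_{ij}$. Let $L$ be its length and $K$ the largest support size. Let $\mathrm{OPT}$ be the largest expected revenue of a randomized auction that is Bayesian incentive compatible (BIC) and interim individually rational (IR).

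### Previous results

*Exact optimization.* Myerson [Mye81] solved the case $m=1$. In general, an optimal auction can be found in time polynomial in the number of buyer types, which can be $nK^m$ [CDW12, AFHHM12]. The problem is #P-hard for one buyer [DDT14]. Liu, Liu and Wang [LLW26] recently showed that it remains #P-hard when that buyer's values are i.i.d. This leaves the question of how well the optimum can be approximated.

*Constant factors.* For one buyer, the better of separate selling and grand bundling is a 6-approximation [BILW14]. The factor was improved to 5.2 [MS21], and recently to 2.645 [Hua26] and 2.5 [GH26]. For these two mechanisms it cannot go below 2.19 [GH26]. For many buyers, Yao [Yao15] obtained a constant factor, and Cai, Devanur and Weinberg [CDW16] obtained the factor 8.

*Approximation schemes.* These were known only in special cases. Daskalakis and Weinberg [DW12] treat symmetric instances with few buyers or few items, and Cai and Huang [CH13] assume monotone hazard rates. Kothari et al. [KMSSW19] give quasi-polynomial schemes for one additive buyer whose values are i.i.d. or have constant support size. Their Open Questions 1 and 2 ask whether even a *subexponential*-time scheme exists for one additive buyer, and for many.

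*Menu size.* Babaioff, Gonczarowski and Nisan [BGN17] showed that $(\log m/\varepsilon)^{O(m)}$ menu entries suffice for a $1-\varepsilon$ fraction of the optimal single-buyer revenue. They asked whether polynomially, or even quasi-polynomially, many entries suffice for fixed $\varepsilon$.

### New results

Throughout, $f$ denotes computable functions, and the exponent in $L^{O(1)}$ does not depend on $\varepsilon$.

**Theorem 1.** There is a randomized algorithm that runs in time $f(\varepsilon)L^{O(1)}$ and, with probability at least $1-2^{-L}$, outputs an auction that is exactly BIC, is ex-post IR, and has revenue at least $(1-\varepsilon)\mathrm{OPT}$. Running the auction takes expected time $f(\varepsilon)L^{O(1)}$.

**Theorem 2.** Consider one additive buyer with $m$ independent values, having arbitrary distributions and finite optimal revenue. Some menu with at most $m+f(\varepsilon)$ entries earns a $1-\varepsilon$ fraction of the optimal revenue. It consists of $f(\varepsilon)$ lotteries and at most one offer per item to buy that item alone. In the worst case, $(1-\varepsilon)m$ entries are necessary.

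The main step concerns one buyer and a seller who pays a convex cost $C_j(x_j)$ to supply item $j$ with probability $x_j$. Section 2 gives the definitions.

**Theorem 3.** Given such an instance, a randomized algorithm running in time $f(\varepsilon)(Ls)^{O(1)}$ outputs, with probability at least $1-2^{-s}$, a mechanism $N$ such that
$$\mathrm{Rev}(N)-\mathrm{Cost}(N)\ \ge\ (1-\varepsilon)\mathrm{Rev}(M)-\mathrm{Cost}(M)\qquad\text{for every mechanism }M .$$
The mechanism $N$ has nonnegative prices and can be evaluated in time $f(\varepsilon)L^{O(1)}$.

Our function $f$ is of tower type, so the algorithm is not practical. We do not decide whether a fully polynomial scheme exists. For $n\ge2$, the dominant-strategy version of the problem also remains open.

### Method

At a suitable scale, a typical buyer has a bounded number of unusually valuable items, and her surplus from the other items is concentrated. We sort the items into boundedly many classes. We then average a given mechanism over everything except the classes and ranks of the unusual items.

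Averaging could make it profitable to hide an unusual item, or to fake one. To exclude this, we find a band of ranks that contains many items but contributes almost nothing. A hidden or faked item can be planted in this band without noticeably changing the distribution of values. Thus every deviation in the averaged mechanism was, up to a small error, available in the original one (Section 3).

For many buyers, we put a smooth penalty on overallocating each item. Its derivative is a convex cost for each buyer. Repeated approximate best responses to these costs converge to a near-optimal auction (Section 6).

We use several known ideas:

- discounting prices to repair approximate incentives, usually credited to Nisan (see [BBHM05]);
- the core–tail decomposition [LY13, BILW14];
- serving very high values by single-item offers [BGN17, KMSSW19];
- grouping and symmetrizing similar items [DW12, KMSSW19];
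- Bernoulli factories for exact incentive compatibility [DHKN17].

## 2. One buyer with costs: notation and tools

We assume that $1/\varepsilon$ is an integer larger than a suitable absolute constant. The notation $O(\cdot)$ hides absolute constants only. It suffices to prove the theorems with $O(\varepsilon)$ in place of $\varepsilon$.

The values $v_1,\dots,v_m\ge0$ are independent and finitely supported. Each cost $C_j:[0,1]\to[0,\infty)$ is continuous, piecewise linear, convex and nondecreasing, with $C_j(0)=0$. Write $C(x)=\sum_jC_j(x_j)$.

An *option* is an allocation $x\in[0,1]^m$ with a price $p$. Its *fee* is $\varphi=p-C(x)$. A *mechanism* assigns an option to each $v$ in the support, so that the utility $u(v)=v\cdot x(v)-p(v)$ satisfies
$$u(v)\ge0,\qquad u(v')\ge u(v)+(v'-v)\cdot x(v). \tag{1}$$
In particular, $x_j(v)$ is nondecreasing in $v_j$. We write Rev, Cost and Profit for the expectations of $p$, $C(x)$ and $\varphi$.

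A *menu* is a set of options containing the null option $(0,0)$. It defines a mechanism: the buyer takes a best option, breaking ties toward the larger fee.

Define the surpluses
$$\sigma_j(t;y)=\max_{0\le x\le y}\big(tx-C_j(x)\big),\qquad \sigma_j(t)=\sigma_j(t;1),\qquad \sigma_j=\sigma_j(v_j),\qquad S=\sum_j\sigma_j .$$
The function $\sigma_j(t;y)$ is nonnegative, nondecreasing in both arguments, and concave in $y$. Always
$$u+\varphi=\sum_j\big(v_jx_j-C_j(x_j)\big)\le S. \tag{2}$$

Let $\Pi_j$ be the optimal profit from item $j$ alone, and let $\Pi=\sum_j\Pi_j$. The seller may charge a fee $t$ and then supply item $j$ at cost. Hence
$$t\Pr[\sigma_j\ge t]\le\Pi_j,\qquad\text{and therefore}\qquad \mathbb ES\le K\Pi. \tag{3}$$

To *discount* a menu is to multiply all its fees by $1-\varepsilon$. The *regret* of an option, for a given buyer, is her best utility on the undiscounted menu minus her utility from that option.

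**Lemma 1.** If an option on the menu has fee $\varphi$ and regret at most $e$, then every best option of the discounted menu has undiscounted fee at least $\varphi-e/\varepsilon$.

*Proof.* Let $u$ be the undiscounted utility of the first option, and let $u',\varphi'$ be the undiscounted utility and fee of the second. Then $u'+\varepsilon\varphi'\ge u+\varepsilon\varphi$ and $u'\le u+e$. ∎

Let $1/\delta$ be an integer, and call $\{0,\delta,\dots,1\}$ the *$\delta$-grid*. For $y\in[0,1]$, let $\mathrm{rd}(y)$ be the smallest grid point that is at least $(1-\delta)y$. For a random $X\in[0,1]$, put
$$\langle X\rangle=\mathrm{rd}\big(\mathbb E\,\mathrm{rd}(X)\big).$$
This is a grid point within $2\delta$ of $\mathbb EX$, and it is monotone in $X$.

**Lemma 2.** Let $H\ge1$. Let $F_j:[0,1]\to[-H,H]$, for $j\in c$, be concave functions that differ by at most $\delta$ at each grid point. Then, for every random pair $(J,X)\in c\times[0,1]$ and every $j\in c$,
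$$F_j(\langle X\rangle)\ge\mathbb E F_J(X)-5\delta H .$$

*Proof.* We have $\mathrm{rd}(y)=(1-\delta)y+\delta y'$ for some $y'\in[0,1]$. By concavity, applying rd loses at most $2\delta H$. Now apply rd to $X$, replace $F_J$ by $F_j$, use Jensen's inequality, and apply rd again. ∎

**Lemma 3.** The profit of a mechanism with nonnegative fees can be estimated within $\tau\,\mathbb ES$, with failure probability $2^{-s}$, from $O(s/\tau^2)$ evaluations. The estimate lies in $[0,\mathbb ES]$.

*Proof.* Assume $\mathbb ES>0$. Draw $(j,t)$ with probability $\Pr[v_j=t]\,\sigma_j(t)/\mathbb ES$. Set $v_j=t$ and draw the other values from the prior. The resulting $v$ has density $S(v)/\mathbb ES$ relative to the prior. By (2), the estimator $\varphi(v)\,\mathbb ES/S(v)$ is unbiased and lies in $[0,\mathbb ES]$. Apply Hoeffding's inequality. ∎

## 3. Bounded instances

Let $H\ge1$. A *bounded instance* has $v_j\le H$ and $C_j(1)\le H$ for all $j$. It also comes with concave nonincreasing functions $h_j:[0,1]\to[0,\infty)$, computable in polynomial time, such that
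$$\sum_j\big(\mathbb E\sigma_j+h_j(0)\big)<H .$$
In Section 4, $h_j(y)$ will be the profit available from very high values of item $j$ when no cheap option offers more than $y$ of that item.

Suppose that some items are *dropped* and the rest are partitioned into *classes*. A *contract* consists of a fee, an *allowance* $y_c$ for each class $c$, and a list of *slots* $(c_a,\xi_a)$. A buyer who takes the contract:

- names distinct items $j_a\in c_a$, one for each slot, and receives exactly $\xi_a$ of item $j_a$;
- takes any amount up to $y_c$ of each unnamed item of class $c$;
- pays the fee plus the cost of what she receives.

Dropped items are not allocated. Her best use of a contract is found by solving an assignment problem.

A *scheme* consists of such a partition, a finite set of contracts with nonnegative fees, and a cap $Y_j$ for each item such that no contract allocates more than $Y_j$ of item $j$. A scheme defines a menu.

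**Proposition 4.** For a bounded instance, one can compute in time $f(\varepsilon,H)L^{O(1)}$ a list of at most $f(\varepsilon,H)$ schemes, each with at most $f(\varepsilon,H)$ contracts, with the following property. Let $M$ be a mechanism with nonnegative fees, prices at most $P\le H$, and allocations at most $z\in[0,1]^m$. Then some scheme in the list satisfies both

(a) $\sum_jh_j(Y_j)\ge\sum_jh_j(z_j)-O(\varepsilon)$, and

(b) $\mathbb E\min\{P,\varphi^*(v)\}\ge\mathrm{Profit}(M)-O(\varepsilon)$.

Here $\varphi^*(v)$ is the least undiscounted fee among the best options for $v$ in the discounted menu of the scheme.

The rest of this section proves the proposition. The symbols $x,u,\varphi$ refer to $M$.

### 3.1 Ranks and the choice of scale

Choose weights $w_j>0$ with $\sum_jw_j=1$ and $\mathbb E\sigma_j+h_j(0)\le Hw_j$. Write $w(c)$ for the weight of a set $c$ of items.

Let $Z$ be a Poisson process of points $(j,\rho)\in[m]\times(0,\infty)$ with intensity $w_j\,d\rho$. We call $\rho$ the *rank* of the point. Let $\rho_j$ be the smallest rank on item $j$. Define the nonincreasing function
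$$V_j(\rho)=\max\big\{t\in\operatorname{supp}v_j:\ \Pr[v_j\ge t]>1-e^{-w_j\rho}\big\}.$$
The numbers $V_j(\rho_j)$ are independent and distributed as the $v_j$. So we set $v_j=V_j(\rho_j)$ and regard $v,x,u,\varphi$ as functions of $Z$. Small ranks correspond to high values.

For an integer $R$, put
$$k=R^2,\qquad\delta=R^{-3},\qquad G=2^{R^5},\qquad Q=G^3 .$$
Let $\beta=\varepsilon^3/H$. Consider $\lceil4H/\beta\rceil$ stages. The first has $R=\lceil H/\varepsilon^2\rceil$, and each later stage takes for $R$ the number $Q^4$ of the previous stage. At each stage define
$$D=\sum_jx_j\Big(\min\{v_j,V_j(R/2)\}-\min\{v_j,V_j(Q)\}\Big),$$
whose terms are nonnegative, and consider the three numbers
$$H\,w\big(\{j:Q^{-2}<w_j\le R^{-1/2}\}\big),\qquad \mathbb E\sum_j\sigma_j\mathbf 1\{R<\rho_j\le Q\},\qquad \mathbb ED. \tag{4}$$

Summed over the stages, each of the first two is at most $H$, because the ranges are disjoint. The third telescopes to at most $\mathbb E[v\cdot x]=\mathbb E[u+p]\le2H$. We can therefore fix a stage at which *the three numbers in (4) have sum at most $\beta$*.

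Note that $H/R\le\varepsilon^2$ and $k\delta=1/R$. Call an error *negligible* if it is at most $HR^{O(1)}G^{-1/4}$. A sum of $O(k)$ negligible errors is $O(H/R)$.

### 3.2 Classes

An item is *big* if $w_j>R^{-1/2}$, and *small* if $w_j\le Q^{-2}$. All other items are dropped. Each big item is a class by itself.

For a small item $j$, let $\ell_j$ be the value of $V_j$ at the first point of item $j$ with rank greater than $Q$. Then $\ell_j\le v_j$, with equality if $\rho_j>Q$. Put
$$g_j(y)=\mathbb E\,\sigma_j(\ell_j;y)\in[0,Hw_j].$$
We split the small items into at most $G$ groups, each with two properties.

- **(S1)** For all $\rho\in(0,R]$ outside a set of measure $1/R$, the values $V_j(\rho)$ in the group differ by at most $\delta$. We call these ranks *clean* for the group.
- **(S2)** At each point of the $\delta$-grid, each of $C_j$, $g_j/w_j$ and $h_j/w_j$ varies by at most $\delta$ over the group.

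For (S1), note that $V_j(\rho)\ge i\delta$ exactly when $\rho<-\ln(1-\Pr[v_j\ge i\delta])/w_j$. So it suffices that these thresholds, truncated at $R$, agree within $\delta/(HR)$ for $1\le i\le H/\delta$. Both properties are thus obtained by approximating and rounding $O(HR^3)$ numbers per item, each to one of $O(R^6)$ values. This gives at most $G$ groups and can be done in the stated time.

Drop the groups of weight less than $1/(RG)$. The remaining groups are the *diffuse* classes. For a big item, all ranks count as clean. By (4), the dropped items have total weight at most $\beta/H+1/R$, and
$$B:=\sum_{j\text{ dropped}}\sigma_j+\sum_j\sigma_j\mathbf 1\{R<\rho_j\le Q\}\qquad\text{satisfies}\qquad \mathbb EB=O(\varepsilon^2). \tag{5}$$

A *random item* of a class $c$ equals $j$ with probability $w_j/w(c)$. In a diffuse class this probability is at most $1/Q$. So, among $2k$ independent random items of diffuse classes, two coincide with probability at most $4k^2/Q$. We call this a *collision*. We need two more facts about diffuse classes.

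**Concentration.** For a small item, $\Pr[\rho_j\le Q]\ge w_jQ/2$. Since $\mathbb E\sigma_j\le Hw_j$, it follows that
$$\sigma_j(\ell_j)\le\sigma_j(V_j(Q))\le2H/Q. \tag{6}$$
Hence $\sum_{j\in c}\sigma_j(\ell_j;y)$ has variance at most $2H^2/Q$. Write $\bar g_c(y)=\sum_{j\in c}g_j(y)$ for its mean. Summing over diffuse classes $c$ and grid points $y$,
$$\Delta:=\sum_{c,y}\Big|\sum_{j\in c}\sigma_j(\ell_j;y)-\bar g_c(y)\Big|\qquad\text{satisfies}\qquad\mathbb E\Delta=O(H/R). \tag{7}$$

**Planting.** The *band* of a diffuse class $c$ is $c\times(R,Q]$. A *planted point* of $c$ is a random item of $c$ with an independent uniform rank in $(R,Q]$. The band contains a Poisson number of points, with mean $\lambda_c=(Q-R)w(c)\ge G$. Given their number, they are independent planted points.

If $W$ is Poisson with mean $\lambda$, then $W$ and $W+1$ have total variation distance $\frac12\mathbb E|W/\lambda-1|\le\lambda^{-1/2}$. Therefore:

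> **(P)** Adding at most $k$ independent planted points, of prescribed classes, changes the joint law of the points in the bands by at most $kG^{-1/2}$ in total variation.

### 3.3 The averaged contracts

The *profile* of $Z$ is a list of *marks* $a=(c_a,\rho_a)$, each giving a class and a rank. There is one mark for each point of rank at most $R$ in a diffuse class. There is also one for the first point of each big item, if its rank is at most $R$. The profile does not record which item of a diffuse class carries a mark.

A profile is *regular* if it has at most $k$ marks, every big item is marked, and all ranks are clean. The probability of an irregular profile is at most
$$1/R+\sqrt R\,e^{-\sqrt R}+1/R=O(1/R).$$

Let $Z_0$ consist of all points of dropped items and all points of rank greater than $R$ in diffuse classes. Conditioned on a regular profile $A$, the process is distributed as
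$$Z_A=Z_0\cup\{(J_a,\rho_a):a\in A\},$$
where the $J_a$ are random items of the classes $c_a$, independent of each other and of $Z_0$. We omit the later points of big items, which do not affect $v$. Write $\mathbb E_A$ for expectation under $Z_A$, and put $U(A)=\mathbb E_Au$.

Fix a representative item in each class $c$, and write $V_c$ and $C_c$ for its functions. Put
$$b_a=V_{c_a}(\rho_a),\qquad \bar b_c=\max_{j\in c}V_j(R).$$
Thus $b_a$ approximates the value of an item marked $a$, and $\bar b_c$ bounds the value of an unmarked item of $c$.

The *contract of a regular profile $A$* is defined as follows.

- Each mark $a$ gives a slot $(c_a,\xi_a)$, with $\xi_a=\langle x_{J_a}(Z_A)\rangle$.
- Each diffuse class $c$ has allowance $y_c=\langle x_J(Z_A\cup\{(J,\rho)\})\rangle$, where $(J,\rho)$ is an independent planted point of $c$. Big items have allowance $0$.
- The fee $\varphi_A$ is the following number, rounded down to a multiple of $\delta$:
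$$\sum_{a\in A}\big(b_a\xi_a-C_{c_a}(\xi_a)\big)+\sum_{c\text{ diffuse}}\bar g_c(y_c)-U(A). \tag{8}$$

**Lemma 5.** $\varphi_A\ge\mathbb E_A\varphi-\mathbb E_AB-O(H/R)$.

*Proof.* By (2), $U(A)+\mathbb E_A\varphi=\mathbb E_A\sum_j(v_jx_j-C_j(x_j))$. We split this sum into three parts.

Dropped items and items with $R<\rho_j\le Q$ contribute at most $\mathbb E_AB$.

For marked items, collisions cause a negligible error. Without a collision, $v_{J_a}\le b_a+\delta$. Apply Lemma 2 to the functions $x\mapsto b_ax-C_j(x)$. The marked items then contribute at most $\sum_a(b_a\xi_a-C_{c_a}(\xi_a))+O(H/R)$.

Each remaining item $j$ is diffuse and has $\rho_j>Q$, so $v_j=\ell_j$. For $\rho\in(R,Q]$, monotonicity gives
$$x_j(Z_A)\le X_j:=x_j(Z_A\cup\{(j,\rho)\}).$$
So the term of $j$ is at most $\sigma_j(\ell_j;X_j)$. This bound is nonnegative, so we may sum it over all diffuse items, whatever their ranks.

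The variable $X_j$ does not depend on the points of item $j$ beyond rank $Q$, so it is independent of $\ell_j$. Averaging over $\rho$, class $c$ contributes at most
$$\sum_{j\in c}\mathbb E\,g_j(X_j)=w(c)\,\mathbb E\big[g_J(X_J)/w_J\big]\le\bar g_c(y_c)+5\delta H\,w(c),$$
by Lemma 2. Comparing with (8) proves the lemma. ∎

The next lemma is the main step. It bounds what a buyer with profile $A'$ can obtain from the contract of $A$.

**Lemma 6.** Let $A$ and $A'$ be regular, and let $\xi,y$ belong to the contract of $A$. Match some marks $a\in A$ one-to-one with marks $a'\in A'$ of the same class, including all marks of big items. Call the unmatched marks of $A$ *faked* and those of $A'$ *hidden*. Then
$$U(A)+\sum_{a\sim a'}(b_{a'}-b_a)\xi_a+\sum_{a\text{ faked}}(\bar b_{c_a}-b_a)\xi_a+\sum_{a'\text{ hidden}}b_{a'}y_{c_{a'}}\ \le\ U(A')+\mathbb E_AD+O(H/R).$$

*Proof.* Draw one independent random item for each matched pair, each faked mark and each hidden mark. With a common $Z_0$, this defines $Z_A$ and $Z_{A'}$.

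Form $\hat Z$ from $Z_A$ by adding a point on the item of each hidden mark. Form $\hat Z'$ from $Z_{A'}$ by adding a point on the item of each faked mark. All added ranks are independent and uniform in $(R,Q]$. Thus $\hat Z$ is $Z_A$ plus at most $k$ independent planted points, and $\hat Z'$ is $Z_{A'}$ plus at most $k$ independent planted points.

The vectors $v(\hat Z)$ and $v(\hat Z')$ differ only on the drawn items. Write $\hat x=x(\hat Z)$ and $\hat v=v(\hat Z)$. If there is no collision, (1) gives
$$
\begin{aligned}
u(\hat Z')\ge u(\hat Z)&+\sum_{a\sim a'}(b_{a'}-b_a)\,\hat x_{J_a}+\sum_{a\text{ faked}}\big(V_{J_a}(Q)-b_a\big)\,\hat x_{J_a}\\
&+\sum_{a'\text{ hidden}}\big(b_{a'}-\hat v_{J_{a'}}\big)\,\hat x_{J_{a'}}-O(k\delta).
\end{aligned}\tag{9}
$$
If there is a collision, (9) fails by at most $O(kH)$, which is negligible in expectation. We now take expectations term by term.

*Utilities.* With or without planted points, the utility is at most $2kH$ plus the total surplus of the non-big items under $Z_0$. The latter is a sum of independent variables in $[0,H]$ with total mean at most $H$. So all these utilities have $L^2$ norm $O(kH)$. By (P), a maximal coupling and the Cauchy–Schwarz inequality, $\mathbb Eu(\hat Z')$ and $\mathbb Eu(\hat Z)$ equal $U(A')$ and $U(A)$ up to negligible errors.

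*Matched marks.* By (P), we may remove the planted points at negligible cost. The term then has expectation $(b_{a'}-b_a)\xi_a\pm O(\delta H)$.

*Faked marks.* Remove the planted points again. By (S1), class $c_a$ has a clean rank in $[R/2,R]$. Let $\rho^\circ$ be the larger of that rank and $\rho_a$. It is clean, so
$$\bar b_{c_a}\le V_{J_a}(\rho^\circ)+\delta\le\min\{V_{J_a}(\rho_a),V_{J_a}(R/2)\}+\delta .$$
Without a collision, it follows that
$$\sum_{a\text{ faked}}\big(\bar b_{c_a}-V_{J_a}(Q)\big)\,x_{J_a}(Z_A)\le D(Z_A)+k\delta .$$
Hence the faked terms have total expectation at least $\sum_{a\text{ faked}}(\bar b_{c_a}-b_a)\xi_a-\mathbb E_AD-O(H/R)$.

*Hidden marks.* Fix a hidden mark $a'$, and write $c=c_{a'}$ and $J=J_{a'}$. By (P), we may remove all planted points except its own. Then $\mathbb Ex_J$ is within $2\delta$ of $y_c$. It remains to show that $\mathbb E[v_Jx_J]$ is negligible.

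Item $J$ has another point in the band with probability at most $1/Q$. On the complementary event we use the Mecke formula for a planted point $\pi$ of $c$:
$$\mathbb E\,F(Z_A\cup\{\pi\},\pi)=\lambda_c^{-1}\,\mathbb E\sum_{\pi'\in Z_A\text{ in the band of }c}F(Z_A,\pi').$$
Take for $F$ the product of $v_Jx_J$ and the indicator that $\pi$ is the only band point of its item $J$. Each item then appears at most once on the right. Therefore
$$\mathbb E[v_Jx_J]\le H/Q+\lambda_c^{-1}\,\mathbb E_A[v\cdot x].$$
This is negligible, because $\mathbb E_A[v\cdot x]=\mathbb E_A[u+p]=O(kH)$.

Substituting these estimates into (9) proves the lemma. ∎

### 3.4 Proof of Proposition 4

Our scheme contains the contract of every regular profile $A$ with $\mathbb E_AD\le\varepsilon^2$ and $\varphi_A\ge0$. Every item of a class $c$ has cap $\langle z_J\rangle$, where $J$ is a random item of $c$. Dropped items have cap $0$. The caps are valid because $\langle\cdot\rangle$ is monotone.

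These contracts have at most $k$ slots. Their quantities and the caps lie on the $\delta$-grid, and their fees are multiples of $\delta$ in $[0,(k+1)H]$. The partition at each stage does not depend on $M$. So we may list all schemes of this form, with caps constant on classes, at all stages. Their number and their sizes are bounded in terms of $\varepsilon$ and $H$.

For (a), apply Lemma 2 to the functions $h_j/w_j$ in each class. The total loss is at most $5\delta H$. The dropped items lose at most $\beta+H/R$.

For (b), call $Z$ *typical* if its profile $A'$ is regular, $\mathbb E_{A'}D\le\varepsilon^2$, and its marks lie on distinct items. By (4) and Markov's inequality, $Z$ is atypical with probability at most $\beta/\varepsilon^2+O(1/R)=O(\varepsilon/H)$. Fix a typical $Z$.

*Utility from any contract.* Suppose the buyer uses the contract of a profile $A$ in the scheme. Match a slot $a$ with a mark $a'\in A'$ if the item she names for $a$ carries $a'$. Up to $O(\delta)$ per item in the first three cases, her surplus is at most

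- $b_{a'}\xi_a-C_{c_a}(\xi_a)$ from a named marked item;
- $\bar b_{c_a}\xi_a-C_{c_a}(\xi_a)$ from a named unmarked item;
- $b_{a'}y_{c_{a'}}$ from an unnamed marked item;
- $\sum_c\bar g_c(y_c)+B+\Delta$ from all other items together.

Subtract the fee (8) and apply Lemma 6. Her utility is at most
$$U(A')+\varepsilon^2+B+\Delta+O(H/R).$$
This bound also covers the null option, since $U(A')\ge0$.

*Utility from her own contract.* Suppose she takes the contract of $A'$ and names her marked items. Each unnamed diffuse item yields at least $\sigma_j(\ell_j;y_c)$. By (6), omitting the named items from the sum of these terms loses at most $2kH/Q$. By (8), her utility is at least $U(A')-\Delta-O(H/R)$.

If $\varphi_{A'}\ge0$, her own contract is in the scheme, and this use of it has regret at most
$$B+2\Delta+O(\varepsilon^2). \tag{10}$$
Lemmas 1 and 5, together with $\mathbb E_{A'}\varphi\le P$, give
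$$\min\{P,\varphi^*\}\ \ge\ \mathbb E_{A'}\varphi-\mathbb E_{A'}B-\frac{B+2\Delta+O(\varepsilon^2)}{\varepsilon}.$$
If $\varphi_{A'}<0$, the same inequality follows from Lemma 5 and $\varphi^*\ge0$.

Take the expectation over typical $Z$, and use (5) and (7). Atypical $Z$ account for only $O(\varepsilon)$ of $\mathrm{Profit}(M)$, because $\varphi\le H$. This proves (b). ∎

## 4. Proof of Theorem 3

The algorithm builds a list of candidate mechanisms, all with nonnegative fees. It estimates their profits within $\varepsilon\,\mathbb ES/K\le\varepsilon\Pi$, using Lemma 3, and returns the best. The list includes the optimal single-item mechanisms run side by side, which earn $\Pi$. So the selection loses only a factor $1-O(\varepsilon)$.

Fix a mechanism $M$. Delete its options with $(1-\varepsilon)p<C(x)$, and let the affected types choose again among the remaining options and the null option. This does not decrease $(1-\varepsilon)\mathrm{Rev}-\mathrm{Cost}$. We may therefore assume that every option of $M$ satisfies
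$$\varphi\ge\varepsilon p\ge0. \tag{11}$$
It suffices to find a candidate with profit $(1-O(\varepsilon))\mathrm{Profit}(M)$.

**Normalization.** The list also includes the mechanisms that charge a fee equal to a power of two and supply everything at cost. Only polynomially many powers are relevant. The best of them earns at least $\frac12\sup_tt\Pr[S\ge t]$.

If one of the candidates so far earns $\mathrm{Profit}(M)$, we are done. Otherwise, let $r$ be a power of two between $2\,\mathrm{Profit}(M)$ and $4\,\mathrm{Profit}(M)$. Since $\mathbb ES/K\le\mathrm{Profit}(M)\le\mathbb ES$, the algorithm can try all possible $r$. Scale money so that $r=1$. Then, using (3),
$$\tfrac14\le\mathrm{Profit}(M)\le1,\qquad\Pi\le1,\qquad\Pr[S\ge t]\le\frac1t,\qquad\sum_j\Pr[\sigma_j\ge t]\le\frac1t. \tag{12}$$
It now suffices to lose $O(\varepsilon)$ additively.

**Cheap options and high values.** Let $P_1=\varepsilon^{-2}$ and $P_{i+1}=P_i^4$. For some $P\in\{P_1,\dots,P_{1/\varepsilon}\}$, the options with price in $(P,P^4]$ contribute at most $\varepsilon$ to $\mathrm{Profit}(M)$. The algorithm tries each $P$. It skips any guess $(r,P)$ for which the construction below does not give a bounded instance.

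Put $T=P^2$. An option is *cheap* if its price is at most $P$. A value $v_j$ is *high* if $\sigma_j(v_j)>T$. The *core* is the product distribution obtained by conditioning on no value being high. By (12), that event has probability at least $1-1/T$.

Let $\mu=\mathbb E_{\rm core}S$. In the core, $\operatorname{Var}S\le T\mu$, and $S$ is stochastically smaller than under the prior. If $\mu>0$, the Paley–Zygmund inequality and (12) give
$$\frac{\mu}{4(\mu+T)}\le\Pr\nolimits_{\rm core}[S\ge\mu/2]\le\frac2\mu .$$
Hence
$$\mathbb E_{\rm core}S\le4P,\qquad\mathbb E_{\rm core}S^2\le5P^3. \tag{13}$$

Let $\kappa_j=\max\{x\le1:C_j(x)\le P\}>0$. Let $z_j$ be the largest amount of item $j$ in a cheap option of $M$, counting the null option. By (11), $z_j\le\kappa_j$.

For $y\in[0,\kappa_j]$, consider the mechanisms for item $j$ alone that are defined on its high values $t$, have nonnegative fees, and give utility at least $\max\{0,ty-P\}$. Let $h_j(y)$ be the largest value of $\mathbb E[\varphi(v_j)\mathbf 1\{v_j\text{ high}\}]$ over these mechanisms.

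This is a linear program of polynomial size. It is feasible, because we can offer $y$ at price $P$. The function $h_j$ is nonincreasing and at most $\Pi_j$. It is concave, because averaging the allocations and prices of two mechanisms averages the utilities and yields at least the average fee.

**An upper bound for $M$.** Let $M^\circ$ be the mechanism on the core in which types with a cheap option keep it and the other types choose a best cheap option. We claim that
$$\mathrm{Profit}(M)\le\mathrm{Profit}_{\rm core}(M^\circ)+\sum_jh_j(z_j)+O(\varepsilon). \tag{14}$$

First suppose that no value is high. Cheap options contribute at most $\mathrm{Profit}_{\rm core}(M^\circ)$, and prices in $(P,P^4]$ contribute at most $\varepsilon$. A larger price implies $S\ge\varphi>\varepsilon P^4$, by (2) and (11). So such options contribute at most $\mathbb E_{\rm core}S^2/(\varepsilon P^4)\le5\varepsilon$.

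Now suppose that some value is high, and let $j^*$ be an item of largest surplus. For each $j$, define
$$\varphi_j(v)=p(v)-\sum_{l\ne j}v_lx_l(v)-C_j(x_j(v)).$$
Then $\varphi\le\varphi_{j^*}+\sum_{l\ne j^*}\sigma_l$.

For fixed $v_{-j}$, the function $\varphi_j$ is the fee of a mechanism for item $j$ alone. Its utility is $u(v)\ge\max\{0,v_jz_j-P\}$. Delete its options with negative fee, and add the null option and the offer of $z_j$ at price $P$. The other types keep their options, and the result is feasible for $h_j(z_j)$. Thus
$$\mathbb E\big[\max\{\varphi_j,0\}\,\mathbf 1\{v_j\text{ high}\}\big]\le h_j(z_j).$$

It remains to bound $\sum_{l\ne j^*}\sigma_l$. If $\sigma_l\le T$, item $l$ appears only when another value is high, which has probability at most $1/T$. If $\sigma_l>T$, it appears only when another surplus is at least $\sigma_l$. Given $\sigma_l$, this has probability at most $1/\sigma_l$. So the total contribution is at most $4P/T+\sum_l\Pr[\sigma_l>T]=O(\varepsilon)$. This proves (14).

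**The menu.** Measure item $j$ in units of $\kappa_j$. Its core values become
$$\kappa_jv_j\le\sigma_j+C_j(\kappa_j)\le T+P .$$
By (12) and (13), the core with the functions $h_j$ is then a bounded instance with $H=2P^2$. Apply Proposition 4 and return to the original units.

For each scheme in the list and each $j$, take an optimal mechanism for $h_j(Y_j)$. Its options with fee at least $P$ are the *premium options* of item $j$. Add all premium options to the menu of the scheme, and discount the whole menu. These menus are the remaining candidates.

Consider the scheme that Proposition 4 provides for $M^\circ$ and $z$. We bound the undiscounted fee of the option chosen.

If no value is high, the buyer chooses a premium option or a best option of the scheme. The fee is therefore at least $\min\{P,\varphi^*(v)\}$.

Suppose that only $v_j$ is high. Let $\phi$ be the fee assigned to $v_j$ by the mechanism for $h_j(Y_j)$. If $\phi\ge P$, that option is on the menu. It is best among the premium options of $j$, and it gives utility at least $\max\{0,v_jY_j-P\}$. Contracts and premium options of other items give at most $v_jY_j+\sum_{l\ne j}\sigma_l$. By Lemma 1, the fee is at least
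$$\phi-P-\frac{P+\sum_{l\ne j}\sigma_l}{\varepsilon}.$$
This bound is trivially true when $\phi<P$. By (12) and (13), the subtracted terms contribute at most $6P/(\varepsilon T)\le6\varepsilon$ in expectation, summed over $j$.

In all other cases the fee is nonnegative. By Proposition 4, the profit of the menu is at least
$$(1-\varepsilon)\Big(1-\frac1T\Big)\Big[\mathrm{Profit}_{\rm core}(M^\circ)+\sum_jh_j(z_j)\Big]-O(\varepsilon).$$
By (14), this is at least $\mathrm{Profit}(M)-O(\varepsilon)$. ∎

## 5. Proof of Theorem 2

Now all costs are zero, so fees are prices and $\sigma_j=v_j$. First assume finite supports. Let $M$ be an optimal mechanism with nonnegative prices, scaled to have revenue $1$. Then (11) and (12) hold. We make two changes to the menu of Section 4.

**One premium option per item.** Suppose item $j$ has high values, and let $t_j$ be a high value maximizing $\pi_j=t_j\Pr[v_j\ge t_j]$. Consider a mechanism feasible for $h_j(y)$.

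A type that receives at most $y$ pays at most $P$. For the other types, the options $(x-y,\,p-P)$ satisfy (1) and have quantities at most $1-y$. Offer those with positive price to a buyer with value $v_j\mathbf 1\{v_j\text{ high}\}$. Since a posted price is optimal for one item [Mye81],
$$h_j(y)\le(1-y)\pi_j+P\Pr[v_j\text{ high}].$$

So we replace the premium options of $j$ by one option: item $j$ alone at price $(1-Y_j)t_j$, included if this price is at least $P$. It gives every $v_j\ge t_j$ utility at least $v_jY_j$. The analysis of Section 4 applies, with an additional loss of at most $P/T$.

**Boundedly many other options.** Split each diffuse class $c$ greedily into at most $R^6+1$ *buckets*, each of weight at most $2R^{-6}w(c)$. Each big item is its own bucket.

Change the contracts so that the buyer names distinct buckets instead of distinct items. She receives $\xi_a$ of every item in the bucket named for slot $a$, and $y_c$ of every other item of class $c$. The caps are unchanged. The number of resulting options is bounded in terms of $\varepsilon$.

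Add to the definition of a typical $Z$ that no two marks share a bucket. This excludes probability $O(k^2R^{-6})=O(1/R)$. Let $W$ be the largest sum of the $\ell_j$ over a bucket of a diffuse class. By (6),
$$\mathbb EW^2\le\sum_{\text{such buckets }b}\Big(H^2w(b)^2+\frac{2H^2w(b)}Q\Big)=O(H^2R^{-6}).$$
Hence $k\,\mathbb EW=O(H/R)$.

Given a naming of buckets, name in each of them its marked item, or any item if it has none, and take the full allowances. The two allocations differ only on unmarked items of the named buckets. These have total value at most $B+kW$. The buyer's own naming of her marked items also arises in this way. So the regret (10) grows by at most $2(B+kW)$, whose expectation is $O(\varepsilon^2)$. Proposition 4 therefore still holds. This proves the upper bound for finite supports.

**General distributions.** Condition on all values being at most $\theta$, and round them down to multiples of $1/\theta$. An option that is best for a value vector has regret at most $m/\theta$ for the rounded vector, and conversely.

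By Lemma 1, discounting transfers a closed menu with nonnegative prices between the conditioned and the rounded distribution, in either direction. It preserves the allocations and the menu size, and loses a factor $1-\varepsilon$ and an additive $m/(\theta\varepsilon)$.

As $\theta\to\infty$, the conditioning event has probability tending to $1$. By monotone convergence, it carries almost all the revenue of a fixed near-optimal mechanism with nonnegative prices. Our size bound does not depend on the support size, so it holds in general.

**Lower bound.** This example is standard; compare [HN13]. Let $v_j=\theta^j$ with probability $\theta^{-j}$, and $v_j=0$ otherwise. Separate selling earns $m$. An entry with price $p$ earns at most
$$p\Pr\Big[\sum_jv_j\ge p\Big]\le\Big(\frac{\theta}{\theta-1}\Big)^2 .$$
For large $\theta$, at least $(1-\varepsilon)m$ entries are needed. ∎

## 6. Many buyers: proof of Theorem 1

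The symbols introduced in this section are local to it. Scale the values so that $\sum_{i,j}\mathbb Ev_{ij}=1$. By (3), selling separately to the best single buyer gives $\mathrm{OPT}\ge1/(nK)$. Put
$$\gamma=\frac{\varepsilon^3}{25},\quad\eta=\frac\gamma8,\quad d=\Big\lceil\frac{6n}\gamma\Big\rceil,\quad\zeta=\frac{\varepsilon\eta}{n^2K},\quad\alpha=\frac{\zeta\gamma^2}{6m},\quad\tau=\frac{\zeta\gamma}{10mnd}.$$

### 6.1 A penalty for overallocating one item

Let $X_1,\dots,X_n$ be independent *requests* for one item. Their laws $\mu=(\mu_1,\dots,\mu_n)$ have full support on the grid $\{0,1/d,\dots,1\}$.

Functions $y_i=y_i(X_i)\in[0,1]$ are *feasible* if some rule that sees the requests, and gives the item to at most one buyer, gives it to each $i$ with conditional probability $y_i(X_i)$. We use two known facts.

- Feasibility holds if and only if $\sum_i\mathbb E[y_i\mathbf 1_{E_i}]\le1-\prod_i(1-\Pr E_i)$ for all events $E_i$ determined by $X_i$ [Bor07].
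- The feasible set is the projection of an explicit polytope of polynomial size, and a rule implementing a feasible $y$ can be found in polynomial time [AFHHM12].

For nonnegative functions $\omega_i=\omega_i(X_i)$, write $\|\omega\|^2=\sum_i\mathbb E\omega_i^2$ and
$$\Gamma(\mu,\omega)=\sum_i\mathbb E[\omega_iX_i]-\mathbb E\max_i\omega_i-\tfrac12\|\omega\|^2 .$$
Define
$$\Psi(\mu)=\max_\omega\Gamma(\mu,\omega),\qquad\Lambda(\mu)=\sum_i\mathbb EX_i-1 .$$
Since $\mathbb E\max_i\omega_i$ is the maximum of $\sum_i\mathbb E[\omega_iy_i]$ over feasible $y$, the minimax theorem gives
$$\Psi(\mu)=\min_{y\text{ feasible}}\tfrac12\|(X-y)^+\|^2. \tag{15}$$
The unique maximizer is $\omega=(X-y)^+$ for an optimal $y$, and it takes values in $[0,1]$. Both $\Psi$ and $\omega$ can be computed exactly in polynomial time by convex quadratic programming [KTK79].

For this $\omega$ and $x\in[0,1]$, put
$$\psi_i(x)=\max_{s\ge0}\Big[sx-\tfrac12s^2-\mathbb E\big(s-\max_{l\ne i}\omega_l\big)^+\Big],$$
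where an empty maximum is $0$. This function is convex and nondecreasing, with $\psi_i(0)=0$ and $\psi_i\le\frac12$. It is the conjugate of a 1-strongly convex function. So its derivative is 1-Lipschitz and equals the maximizing $s$.

Since $\omega_i$ maximizes $\Gamma$ when the other $\omega_l$ are fixed, $\omega_i(x)$ is the maximizing $s$ at every grid point $x$. Thus $\psi_i'=\omega_i$ on the grid.

**Lemma 7.** If $\Psi(\mu)\le2\gamma$ and $\Lambda(\mu)\le2\gamma$, then the functions $(1-\varepsilon)X_i$ are feasible.

*Proof.* Fix events $E_i$. Put
$$s=\sum_i\Pr E_i,\qquad a=\sum_i\mathbb E[X_i\mathbf 1_{E_i}],\qquad b=1-\prod_i(1-\Pr E_i)\ge\frac s{1+s}.$$
It suffices to show that $a\le(1+\varepsilon)b$.

- If $s\le\varepsilon$, then $a\le s\le(1+\varepsilon)b$.
- If $s\ge2/\varepsilon$, then $a\le1+2\gamma\le(1+\varepsilon)b$.
- Otherwise, (15) and the Cauchy–Schwarz inequality give $a\le b+2\sqrt{\gamma s}$. Moreover, $2\sqrt{\gamma s}/b\le2\sqrt\gamma\,(s^{-1/2}+s^{1/2})\le5\sqrt{\gamma/\varepsilon}=\varepsilon$. ∎

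**Lemma 8.** Let $\tilde\mu$ arise from $\mu$ by replacing $\mu_i$ with $(1-\alpha)\mu_i+\alpha\nu$, where $\nu$ is a law on the grid. Then
$$\Psi(\tilde\mu)\le\Psi(\mu)+\alpha\int\psi_i\,d(\nu-\mu_i)+2\alpha^2 .$$

*Proof.* Let $\tilde\omega$ and $\tilde\psi_i$ belong to $\tilde\mu$. Let $q=\|\tilde\omega-\omega\|$, with the norm taken under $\mu$. The function $\Gamma$ is affine in $\mu_i$, and $\tilde\omega_i(x)$ attains the maximum defining $\tilde\psi_i(x)$. Hence
$$\Psi(\tilde\mu)=\Gamma(\mu,\tilde\omega)+\alpha\int\tilde\psi_i\,d(\nu-\mu_i).$$
By strong concavity, $\Gamma(\mu,\tilde\omega)\le\Psi(\mu)-q^2/2$. Also,
$$|\tilde\psi_i-\psi_i|\le\mathbb E\max_{l\ne i}|\tilde\omega_l-\omega_l|\le q .$$
The lemma follows because $2\alpha q-q^2/2\le2\alpha^2$. ∎

### 6.2 The algorithm

For each buyer $i$ we maintain a mixture $M_i$ of single-buyer mechanisms, initially the null mechanism. Her request $X_{ij}$ for item $j$ is generated as follows: draw a component of $M_i$, evaluate its allocation of $j$ at $v_i$, and round it without bias to an adjacent grid point. Thus $\mathbb E[X_{ij}\mid v_i]$ is the allocation of $M_i$.

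With each component we store a *record*, obtained by sampling. It contains:

- an estimate of the revenue, accurate within $\tau$ and lying in $[0,\sum_j\mathbb Ev_{ij}]$ (Lemma 3 with zero costs);
- for each item, a full-support estimate of the law of the request, accurate within $\tau$ in total variation.

The record of a mixture is the mixture of the records, so it has the same accuracy. There will be polynomially many estimates and calls to Theorem 3. We make their total failure probability at most $2^{-L}$ and assume that none fails.

Let $\Psi_j$, $\Lambda_j$ and $\psi_{ij}$ be computed from the recorded laws for item $j$. Let $\bar\psi_{ij}$ be the linear interpolation of $\psi_{ij}$ between grid points, so that $\psi_{ij}\le\bar\psi_{ij}\le\psi_{ij}+d^{-2}$. With $F(s)=\big((s-\gamma)^+\big)^2/\gamma^2$, define the potential and the costs
$$\Phi=\sum_i(\text{recorded revenue of }M_i)-\sum_j\big(F(\Psi_j)+F(\Lambda_j)\big),$$
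$$C_{ij}(x)=F'(\Psi_j)\,\bar\psi_{ij}(x)+F'(\Lambda_j)\,x .$$
The *recorded profit* of a mechanism or mixture for buyer $i$ is its recorded revenue minus the expectation of $\sum_jC_{ij}$ under its recorded laws.

> **One round.** For each buyer $i$, apply Theorem 3 with costs $C_{ij}$ and accuracy $\varepsilon\eta$. Obtain a mechanism $N_i$ and compute its record. If, for some $i$, the recorded profit of $N_i$ exceeds that of $M_i$ by at least $\zeta$, replace $M_i$ by $(1-\alpha)M_i+\alpha N_i$ for one such $i$. Otherwise stop.

**Termination.** Initially $\Psi_j\le n\tau\le\gamma$ and $\Lambda_j<0$, so $\Phi=0$. The recorded revenues always sum to at most $1$. Hence $\Phi\le1$, and whenever $\Phi\ge0$,
$$\Psi_j,\Lambda_j\le2\gamma,\qquad F'(\Psi_j),F'(\Lambda_j)\le2/\gamma. \tag{16}$$

The function $F$ is nondecreasing and satisfies $F(s+t)\le F(s)+F'(s)t+t^2/\gamma^2$. Consider an update for buyer $i$. Let $\mu_{ij}$ and $\nu_j$ be the recorded laws of $M_i$ and $N_i$. By Lemma 8 and (16), the penalty of item $j$ grows by at most
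$$\alpha\int C_{ij}\,d(\nu_j-\mu_{ij})+\frac{3\alpha^2}{\gamma^2}.$$
So $\Phi$ grows by at least $\alpha\zeta-3m\alpha^2/\gamma^2=\alpha\zeta/2$.

Thus (16) always holds, and there are at most $2/(\alpha\zeta)$ updates. This is polynomial in $n,m,K,1/\varepsilon$. Only the sampled records are fed into later rounds, so the costs have polynomial bit length throughout.

**Lemma 9.** At termination, $\mathcal R:=\sum_i\mathrm{Rev}(M_i)\ge(1-3\varepsilon)\mathrm{OPT}$.

*Proof.* Let $M_i^*$ be the interim rule of buyer $i$ in an optimal auction, with allocations $x^*_{ij}(v_i)$. It is a mechanism in the sense of (1). So is $M_i'=(1-\eta)M_i+\eta M_i^*$, formed by averaging allocations and prices. We first show that
$$\sum_i\mathrm{Cost}(M_i')\le\sum_{i,j}\mathbb E\,C_{ij}(X_{ij}), \tag{17}$$
where expectations use the true laws.

By Jensen's inequality, it suffices to show that replacing each $X_{ij}$ by $X_{ij}+\eta(x_{ij}^*-X_{ij})$ does not increase the right side. Fix $j$ and drop this index. We treat the two terms of the costs separately.

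If $F'(\Lambda)>0$, then $\sum_i\mathbb EX_i\ge1+\gamma-n\tau\ge\sum_i\mathbb Ex_i^*$. So the linear term does not increase.

If $F'(\Psi)>0$, then $\Psi>\gamma$. The change in $\sum_i\mathbb E\bar\psi_i$ is at most
$$\eta\sum_i\mathbb E\big[\omega_i(X_i)\,(x_i^*-X_i)\big]+\frac{\eta^2}2\sum_i\mathbb E(x_i^*-X_i)^2+\frac n{d^2}. \tag{18}$$
The optimal auction gives the item to at most one buyer, and $X_i$ depends only on $v_i$ and independent coins. Therefore $\sum_i\mathbb E[\omega_ix_i^*]\le\mathbb E\max_i\omega_i$.

Under the recorded laws, $\sum_i\mathbb E[\omega_iX_i]-\mathbb E\max_i\omega_i\ge\Psi>\gamma$. Under the true laws, this difference is at least $\gamma-2n\tau\ge\gamma/2$. Also, by (16),
$$\sum_i\mathbb E(x_i^*-X_i)^2\le\sum_i\mathbb E[x_i^*+X_i]\le4 .$$
So (18) is at most $-\eta\gamma/2+2\eta^2+n/d^2<0$. This proves (17).

By (16), recorded profits are accurate within $\tau(1+4m/\gamma)\le\zeta/2$. The stopping rule and Theorem 3 therefore give
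$$\mathrm{Rev}(M_i)-\sum_j\mathbb E\,C_{ij}(X_{ij})+2\zeta\ \ge\ \mathrm{Profit}(N_i)\ \ge\ (1-\varepsilon\eta)\mathrm{Rev}(M_i')-\mathrm{Cost}(M_i').$$
Summing over $i$ and using (17),
$$\mathcal R+2n\zeta\ge(1-\varepsilon\eta)\big((1-\eta)\mathcal R+\eta\,\mathrm{OPT}\big).$$
If $\mathcal R\le\mathrm{OPT}$, this yields $\eta(\mathrm{OPT}-\mathcal R)\le2n\zeta+\varepsilon\eta\,\mathrm{OPT}\le3\varepsilon\eta\,\mathrm{OPT}$. ∎

### 6.3 Exact implementation

The auction collects the reports and generates the requests. By (16) and Lemma 7, each item has a rule that, under the recorded laws, serves a request $X$ with probability $(1-\varepsilon)X$. We use this rule to choose a tentative winner.

Under the true laws, a given buyer with request $X$ wins tentatively with some probability $a\ge(1-\varepsilon)X-n\tau$. We do not know $a$. However, we can flip a coin of bias $a$ by running the rule on fresh samples of the other buyers' requests. We now lower the winning probability to exactly $t=(1-2\varepsilon)X$.

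If $X=0$, the item is withheld. Otherwise $X\ge1/d$, so $a-t\ge\varepsilon/(2d)$ and
$$\frac{1-a}{1-t}\le1-\frac{\varepsilon}{2d}.$$
Huber's Bernoulli factory [Hub16] takes numbers $A>1$ and $\vartheta\in(0,1)$ and a coin of unknown bias $q\le(1-\vartheta)/A$. It produces a coin of bias exactly $Aq$, using $O(A/\vartheta)$ flips in expectation. With $A=1/(1-t)\le1/(2\varepsilon)$, it gives a coin of bias $(1-a)/(1-t)$ in expected polynomial time.

Repeat the following until a decision is made:

1. With probability $t$, give the item to the tentative winner and stop.
2. Otherwise flip the factory's coin. On tails, withhold the item and stop.

An iteration gives the item with probability $t$ and continues with probability $1-a$. So the tentative winner receives the item with probability exactly $t/a$, after $1/a\le2d$ iterations in expectation.

Let $(x_i,p_i)$ be the allocation and price rules of $M_i$. The interim allocation of buyer $i$ is now exactly $(1-2\varepsilon)x_i(v_i)$. Charge her the fraction
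$$\frac{p_i(v_i)}{v_i\cdot x_i(v_i)}\in[0,1]$$
of her reported value for the items she receives, and nothing if the denominator is zero. This is ex-post IR, and her interim payment is $(1-2\varepsilon)p_i(v_i)$.

Her interim rule is a positive multiple of $M_i$, so it satisfies (1) and the auction is exactly BIC. By Lemma 9, its revenue is $(1-2\varepsilon)\mathcal R\ge(1-5\varepsilon)\mathrm{OPT}$. This proves Theorem 1. ∎
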